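# Earth Mover's Distance in Near-Linear Time, Beyond Locality-Sensitive Hashing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the Earth Mover's Distance between two $n$-point sets in Euclidean space of any dimension within a factor $O(\log\log n)$ in near-linear time. For every large constant $c$, we also obtain a $c$-approximation in time $n^{1+2^{-\Omega(\sqrt c)}}$, after near-linear preprocessing. The best previous bound was $n^{1+O(1/c^2)}$.

## 1. Introduction

For multisets $A,B\subset\mathbb R^D$ of size $n$, let
$$\mathrm{EMD}(A,B)=\min_{\pi:A\to B\text{ bijective}}\ \sum_{a\in A}|a-\pi(a)|,$$
where $|\cdot|$ is the Euclidean norm. The Chamfer distance drops the requirement that $\pi$ be a bijection, and is widely used as a cheap proxy for EMD. Bakshi, Indyk, Jayaram, Silwal and Waingarten [1] showed that its value can be estimated in near-linear time, although reporting a good map appears to be much harder. The Chamfer distance gives no approximation guarantee for EMD. We show that EMD itself can be estimated much faster than known methods can find a good matching.

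**Previous results.** In high dimension, the best known bounds are as follows.

* The spanners of Har-Peled, Indyk and Sidiropoulos [2], built from locality-sensitive hashing (LSH) and combined with fast flow algorithms [3], give an $O(c)$-approximation in time $n^{1+1/c^2+o(1)}$. See [4] for a recent account.
* In near-linear time, tree embeddings give an approximation of about $\log n$ [5, 6]. Even without its $n^{o(1)}$ overhead, the spanner bound would be near-linear only for $c=\Omega(\sqrt{\log n/\log\log n})$.
* A $(1+\varepsilon)$-approximation takes time $n^{2-\tilde\Omega(\varepsilon^{1/3})}$, by a reduction to closest pair [7].

**New results.** Both algorithms are randomized and succeed with high probability. They make no assumption on the aspect ratio.

**Theorem 1.** *$\mathrm{EMD}(A,B)$ can be approximated within a factor $O(\log\log n)$ in time $O(nD\log n+n\,\mathrm{polylog}\,n)$.*

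**Theorem 2.** *For every fixed $\delta\in(0,1/2]$, $\mathrm{EMD}(A,B)$ can be approximated within a factor $O(\log^2(1/\delta))$ in time $O(nD\log n)+O_\delta(n^{1+\delta})$.*

The previous factor in time $n^{1+\delta}$ was $O(\delta^{-1/2})$, so both theorems improve the approximation exponentially. The algorithms return a value, not a matching. We do not obtain a constant factor in near-linear time, and the proofs are specific to the Euclidean norm.

**Overview.** Section 3 reduces the problem, at a constant loss, to $O(\log\log n)$ distance scales around each point. Section 4 is the core. It estimates the contribution of one scale within a constant factor. There we replace the Lipschitz constraints of the dual problem by a single sub-Gaussian penalty along a Markov chain. We optimize the resulting objective in $O(d)$ steps, where $d$ is a small multiple of $\log n$, and simulate these steps locally with $2^{O(d)}$ samples. Summing over scales gives Theorem 1. For Theorem 2, Section 6 handles all but $O(\log^2(1/\delta))$ of the scales by sparse flow problems.

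We borrow several ideas:

* importance sampling from crude estimates, used in [1] and in Indyk's planar algorithm [8];
* the duality between concentration and transport-entropy inequalities [9];
* spending more samples on earlier, cheaper iterates, as in multilevel Monte Carlo [10] and local matching algorithms [11].

## 2. Preliminaries

We use a real RAM with floor, elementary functions, and uniform and Gaussian samples. We assume $n$ is large. The symbols $\lesssim$ and $\asymp$ hide absolute constants, and $\tilde O$ hides powers of $\log n$. A procedure that exceeds a large multiple of its expected time is aborted. An estimate that lies in a fixed interval with probability $2/3$ is boosted to high probability (w.h.p.) by taking a median.

We use two published tools.

**(T1)** Uncapacitated minimum-cost flow in an undirected graph with $m$ edges can be 2-approximated in time $m^{1+o(1)}$ [3]. Inverse-polynomial precision in lengths and demands suffices in all our applications.

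**(T2)** Let $K$ be a large constant, and take $m\le 2n$ Euclidean points with dimension $O(\log n)$ and aspect ratio $n^{O(1)}$. In time $\tilde O(m^{1+O(1/K)})$ one can build a $K$-spanner [2]. In the same time, for a given $r$, one can build a structure that w.h.p. reports all points within distance $r$ of a query [12]. Its expected query time is $\tilde O(m^{O(1/K)})$ times one plus the number of points within distance $Kr$.

We also use three elementary facts.

**(F1)** Let $\Pi$ be a Gaussian matrix with $q$ rows, scaled so that $\mathbb E\|\Pi v\|_1=|v|$. There is an absolute constant $C_0$ such that, for all $C\ge C_0$ and each $v$, with probability at least $1-(C_0/C)^q$,
$$|v|/C\le\|\Pi v\|_1\le\sqrt q\,|\Pi v|\le C|v|.$$

**(F2)** Rounding to a randomly shifted cubic lattice preserves each $\ell_1$ distance in expectation. A randomly shifted grid of side $s$ separates $x$ and $y$ with probability at most $\|x-y\|_1/s$.

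**(F3)** An $\ell_1$ ball of radius $9q$ contains at most $(20q)^q/q!\le55^q$ points of $\mathbb Z^q$, by comparing volumes.

### Preprocessing

Let $d=\lceil\varepsilon_0\ln n\rceil$ for a sufficiently small absolute constant $\varepsilon_0$. Project the input to $\mathbb R^d$. By (F1), the distortion is constant.

Projecting to a random line and sorting gives $U$ with $\mathrm{EMD}\le U\le n^{O(1)}\mathrm{EMD}$. If $U=0$, we are done. Otherwise, in each coordinate, shrink every gap between consecutive values to at most $2U$. This preserves distances up to $U$ and keeps larger ones above $U$, so EMD is unchanged. Round to a lattice of spacing $U/n^{O(1)}$, apply (F1) again, and rescale.

Put $|v|_*=\|v\|_1/\sqrt d\le|v|$. At a constant loss, we may now assume that distinct input points satisfy
$$1\le|x-y|\le n^{O(1)},\qquad |x-y|\lesssim|x-y|_*.$$
Throughout, the constants in exponents of the form $n^{O(1)}$ and $2^{O(d)}$ do not depend on $\varepsilon_0$. Hence we can make any such $2^{O(d)}$ at most $n^{0.01}$.

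### Truncated transport

For a finite signed measure $\mu$ and $r\in(0,\infty]$, let
$$W_r(\mu)=\sup\{\langle f,\mu\rangle: f\text{ is 1-Lipschitz},\ |f|\le r\}.$$
This is a seminorm. It is nondecreasing in $r$, and convolution with a probability measure does not increase it.

By Kantorovich duality, $W_r(\mu)$ is the least cost $\int|x-y|\,d\pi+r\|e\|_1$ of a *plan*
$$\mu=\int(\delta_x-\delta_y)\,d\pi(x,y)+e,$$
where the two marginals of $\pi$ are at most $\mu^+$ and $\mu^-$.

A *demand* is a restriction of $\mu_{\rm in}=\sum_{a\in A}\delta_a-\sum_{b\in B}\delta_b$ to a set of locations. For a demand, some optimal plan is a partial matching, in which *pairs* pay their length and *singles* pay $r$. Also, $\mathrm{EMD}=W_\infty(\mu_{\rm in})$.

**Lemma 3 (splitting).** *Let $\mu$ be a demand and let $t_i\le r$. Suppose random functions $\psi_i:\operatorname{supp}\mu\to[0,1]$ satisfy*
$$\sum_i\psi_i(x)\le m,\qquad \mathbb E\sum_it_i|\psi_i(x)-\psi_i(y)|\le m|x-y|.$$
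*Then $\mathbb E\sum_iW_{t_i}(\psi_i\mu)\le2mW_r(\mu)$.*

*Proof.* For a pair, $W_t(\psi(x)\delta_x-\psi(y)\delta_y)\le\psi(x)|x-y|+t|\psi(x)-\psi(y)|$. For a single, $W_t(\psi(x)\delta_x)\le r\psi(x)$. Sum over $i$ and over an optimal partial matching. ∎

**Lemma 4 (crude matching, after [5]).** *Given a demand with $m$ units and $n^{-O(1)}\le r\le n^{O(1)}$, in time $\tilde O(m)$ we can find w.h.p. a partial matching of cost $O(\log^2n)W_r(\mu)$ whose pairs have length at most $2r$.*

*Proof.* Take nested, randomly shifted grids with cell diameters $2^{-i}r$, for $i=0,\dots,O(\log n)$, so that each finest cell holds one location. Match greedily within cells, from fine to coarse. The cost is at most $\sum_i2^{-i}rN_i$, where $N_i=\sum_Q|\mu(Q)|$ sums over the cells of level $i$.

Fix an optimal partial matching. Each single contributes at most $1$ to $N_i$. By (F2), each pair $(x,y)$ contributes at most $2d\,2^i|x-y|/r$ in expectation. So the expected cost is $O(d\log n)W_r(\mu)$. Keep the best of $O(\log n)$ trials. ∎

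## 3. Removing the coarse and fine scales

Let $k_0=n^{0.81}$. A demand $\mu$ is *$r$-sparse* if every open ball of radius $r$ centered in its support has $|\mu|$-mass at most $k_0$.

**Lemma 5.** *In time $\tilde O(n)$ we can compute a number $H$ and $O(\log n)$ demands $\mu^r$, indexed by powers of two $r$, such that with probability $0.9$ each $\mu^r$ is $r$-sparse and*
$$H+\sum_rW_r(\mu^r)\asymp\mathrm{EMD}.$$

*Proof.* Sample a set $Z$ of input points at rate $n^{-0.8}$, and let $\rho(x)=\min_{z\in Z}|x-z|_*$. W.h.p. $|Z|=O(n^{0.2})$, and each input point $x$ has at most $k_0$ input points at $|\cdot|_*$-distance less than $\rho(x)$.

For each power of two $r$, let $x^{(r)}$ be the rounding of $x$ to a randomly shifted lattice of spacing $r/\sqrt d$. Then $|x-x^{(r)}|_*\le r$. Draw $\tau$ uniformly from $[2,3]$. For $x\notin Z$, let $r(x)$ be the largest $r$ that passes the test $\rho(x^{(r)})\ge\tau r$, and set $\tilde x=x^{(r(x))}$. The test passes if $\rho(x)\ge4r$ and fails if $\rho(x)<r$, so
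$$\rho(x)/8<r(x)\le\rho(x).$$
For $x\in Z$, set $r(x)=0$ and $\tilde x=x$.

Let $\mu^r$ be the restriction of $\mu_{\rm in}$ to $\{r(x)=r\}$. It is $r$-sparse. Let $H$ be a 2-approximation to the EMD between the rounded multisets, in the norm $|\cdot|_*$.

*Time.* For each $x$, scan the scales downward. Every lattice point visited at scale $r$ is within $|\cdot|_*$-distance $9r$ of $Z$. By (F3), only $O(|Z|55^d\log n)\le n^{0.21}$ distinct lattice points are visited in total. Compute $\rho$ once for each by brute force, and compute $H$ by (T1) on the complete graph.

*Upper bound.* We claim that
$$\mathbb E\big[(r(x)+r(y))\mathbf 1_{r(x)\ne r(y)}\big]\lesssim|x-y|,\qquad \mathbb E|\tilde x-\tilde y|_*\lesssim|x-y|.\tag{1}$$
The first bound is immediate if $|x-y|_*\ge\rho(x)/2$. Otherwise, $r(x)\neq r(y)$ forces the two tests to disagree at one of $O(1)$ scales $r\asymp\rho(x)$. At each such scale this has probability at most $\mathbb E|x^{(r)}-y^{(r)}|_*/r=|x-y|_*/r$. For the second bound, use the first when $r(x)\ne r(y)$, and otherwise sum (F2) over the $O(1)$ possible values of $r(x)$.

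By (1) and Lemma 3, $\mathbb E[H+\sum_rW_r(\mu^r)]\lesssim\mathrm{EMD}$.

*Lower bound.* Fix $Z$. Let $W_Z$ be the supremum of $\langle g,\mu_{\rm in}\rangle$ over 1-Lipschitz $g$ that vanish on $Z$. Such a $g$ has $|g(x)|\lesssim r(x)$, so $W_Z\lesssim\sum_rW_r(\mu^r)$. By duality, there is a partial matching of cost $W_Z$ in which singles pay their distance to $Z$.

Extend an optimal dual function for EMD to a function $F$ on $\mathbb R^d$ that is $O(1)$-Lipschitz for $|\cdot|_*$. Then
$$\mathrm{EMD}\le O(H)+\sum_x\mu_{\rm in}(x)\big(F(x)-F(\tilde x)\big).$$
In the last sum, a pair of the matching contributes $O(|x-y|+|\tilde x-\tilde y|_*)$ and a single contributes $O(\rho(x))$. By (1), these nonnegative bounds have total expectation $O(W_Z)$. Markov's inequality finishes both directions. ∎

It remains to estimate $W_r(\mu)$ for an $r$-sparse demand. Rescale so that $r=1$, and let $\eta$ be the largest power of two that is at most $1/d$.

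**Lemma 6.** *For a 1-sparse demand $\mu$, we can approximate $W_\eta(\mu)$ within a constant factor, w.h.p., in time $\tilde O(n)$.*

*Proof.* Take a randomly shifted grid of side $1/\sqrt d$, and let $\mu_Q$ be the restriction of $\mu$ to the cell $Q$. By the triangle inequality, (F2) and Lemma 3, we have $\sum_QW_\eta(\mu_Q)\asymp W_\eta(\mu)$ with probability $0.99$.

Lemma 4 gives $O(\log^2 n)$-approximations $c_Q$ to all the summands. So importance sampling of $\mathrm{polylog}\,n$ cells, with probabilities proportional to $c_Q$, estimates the sum within a constant factor. A cell holds at most $k_0$ units. We evaluate each sampled summand within a constant factor in time $O(n^{0.9})$: build a spanner by (T2), add a sink at distance $\eta$ from every point, and apply (T1). ∎

## 4. Estimating one scale

Let $\gamma_t=N(0,t^2I/d)$. A sample from $\gamma_t$ has expected length at most $t$.

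**Proposition 7.** *Let $\mu$ be a $t$-sparse demand, with $n^{-O(1)}\le t\le n^{O(1)}$. Let $\chi:\operatorname{supp}\mu\to[0,1]$ be $O(1/t)$-Lipschitz and computable in expected time $n^{0.1}$ per point. In time $\tilde O(n)$ we can compute $V$ such that w.h.p.*
$$W_t(\gamma_t*(\chi\mu))\le V\lesssim W_t(\chi\mu)+2^{-d/2}W_t(\mu).$$

Theorem 1 needs only $\chi=1$. In this section, assume $\mu\neq0$ and rescale so that $t=R:=\sqrt{2d}$. Let $\varphi$ be the standard Gaussian density and let $h=\varphi*(\chi\mu)$. Then $\gamma_t*(\chi\mu)=\varphi*h$.

### 4.1 A Markov chain

Apply Lemma 4 at scale $1$. For each pair or single $e$, choose an endpoint $a_e$, called its *anchor*, and let $w_e\in[n^{-O(1)},2]$ be its cost. With $\varphi_2$ the density of $N(0,4I)$, put
$$p(x)=\sum_ew_e\varphi_2(x-a_e),\qquad m=|h|+2^{-d}p,\qquad M=\int m.$$
For $|u|\le2$, both $\varphi(x-u)$ and $|\nabla\varphi(x-u)|$ are $O(2^d)\varphi_2(x)$. Applying this to each pair and single gives
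$$2^{-d}p\le m\le O(2^d)p.\tag{2}$$
The function $\varphi*\operatorname{sign}h$ is 1-Lipschitz and bounded by $1$, so $\int|h|\le W_1(\chi\mu)$. Therefore
$$M\lesssim W_R(\chi\mu)+2^{-d/2}W_R(\mu).\tag{3}$$

Draw $X$ with density $m/M$. Given $X$, draw independently two points $Y,Y'\sim N(X,I)$ and a sign $S\in\{\pm1\}$ with mean $h(X)/m(X)$. A *query* either samples $(S,Y,Y')$, or samples $(S,Y')$ conditionally on $Y=y$, where $y$ is a point returned earlier.

**Lemma 8.** *In time $\tilde O(n)$ we can simulate $2^{O(d)}$ adaptive queries up to total variation error $o(1)$, and find $\hat M\in[M,2M]$ w.h.p.*

*Proof.* Sample $X$ by rejection from $p$. Given $Y=y$, propose instead from the density proportional to $p(x)\varphi(y-x)$. To do so, choose $e$ with weight $w_e\exp(-|y-a_e|^2/10)$, and draw from $N\big(\frac{a_e+4y}5,\frac45I\big)$. By (2), each query needs $2^{O(d)}$ proposals in expectation. Also, $2^{O(d)}$ samples of $m/p$ under $p$ suffice to estimate $M$.

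We now show that a proposal needs only nearby points. Let $\ell=C\sqrt{\log n}$ for a large absolute constant $C$. W.h.p. every standard Gaussian vector that we draw has length at most $\ell$. Anchors that are $\ell$ farther from $y$ than the nearest anchor have total relative weight at most $n^{-10}$, and we ignore them.

Suppose $y$ is within $15\ell$ of an anchor. Then the proposal is within $\frac45\cdot16\ell+\ell<14\ell$ of an anchor, and $Y'$ is within $15\ell$. By induction, all generated points stay within $15\ell$ of an anchor, and there $p\ge n^{-O(1)}$. So the support points within distance $O(\sqrt{\log n})$ determine every probability we need up to $n^{-10}$.

Store the support in a grid of side $R/\sqrt d$. Each cell holds at most $k_0$ units. By volume, a ball of radius $O(\sqrt{\log n})=O(R/\sqrt{\varepsilon_0})$ meets $O(1/\sqrt{\varepsilon_0})^d\le n^{0.01}$ cells. A proposal thus takes time $\tilde O(n^{0.01}k_0n^{0.1})=\tilde O(n^{0.92})$, and all proposals together take time $o(n)$. ∎

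### 4.2 A penalized dual

A *particle* consists of a position $y$ and a trajectory $U_0=0,U_1,U_2,\ldots\in[-R,R]$. The trajectory is generated from $y$ by a randomized rule, independently for different particles.

Place particles at $Y$ and $Y'$, with trajectories $U$ and $U'$. Put $\Delta_k=U_k-U_k'$ and
$$\Psi(z)=e^{z^2/8},\qquad J_k=\mathbb E[SU_k]-\mathbb E\,\Psi(\Delta_k).$$
The next lemma shows that this one penalty can replace all the Lipschitz constraints.

**Lemma 9.**

(a) *If $f$ is 1-Lipschitz, then $\mathbb E\,\Psi(f(Y)-f(Y'))\le\sqrt2$.*

(b) *For every rule, $J_k\le2W_R(h)/M+1$.*

*Proof.* (a) Let $F=f(Y)-f(Y')$. Gaussian concentration, applied conditionally on $X$, gives $\mathbb Ee^{sF}\le e^{s^2}$. For an independent standard normal $\xi$,
$$\mathbb E\Psi(F)=\mathbb Ee^{\xi F/2}\le\mathbb Ee^{\xi^2/4}=\sqrt2.$$

(b) Let $u(x)=\mathbb E[U_k\mid X=x]$ and $E(x)=\mathbb E[\Psi(\Delta_k)\mid X=x]\ge1$. Both are defined for all $x\in\mathbb R^d$.

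Given $X=x$, change the law of the first position to $N(x',I)$. This change has relative entropy $|x-x'|^2/2$, and under the new law $\Delta_k$ has mean $u(x')-u(x)$. Jensen's inequality and the entropy inequality $\mathbb E_Q G\le \mathrm{KL}(Q\|P)+\ln\mathbb E_Pe^G$ give
$$\tfrac18(u(x')-u(x))^2\le\tfrac12|x-x'|^2+\ln E(x).$$
Since $8\ln E\le8(E-1)\le(E+1)^2$, we get
$$|u(x')-u(x)|\le2|x-x'|+E(x)+1.$$
Thus $f(x)=\inf_{x'}\{u(x')+2|x-x'|\}$ is 2-Lipschitz, is bounded by $R$, and satisfies $|u-f|\le E+1$. Consequently
$$M\,\mathbb E[SU_k]=\int uh\le2W_R(h)+\int(E+1)m=2W_R(h)+M\big(\mathbb E\Psi(\Delta_k)+1\big).\qquad∎$$

### 4.3 The update rule

A *neighbor* of a particle at $y$ is a new particle whose position has the law of $Y'$ given $Y=y$. Write $\mathbb E'$ for expectation over a neighbor, with the first particle held fixed. Define
$$\Phi(z)=(1+z^2)\Psi(z),\qquad B_k=\mathbb E'\Phi(\Delta_k),\qquad g_k=\mathbb E[S\mid Y=y]-2\mathbb E'\Psi'(\Delta_k).$$
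Fix a small absolute constant $c>0$, and set $T=\lceil R^2/c\rceil$ and $\alpha=1/T$. Our rule is the Frank–Wolfe step
$$U_{k+1}=(1-\alpha)U_k+\alpha R\operatorname{sign}(\hat g_k),$$
where $\hat g_k$ is the estimate of $g_k$ constructed next. It uses fresh randomness and only the first $k$ steps of other particles, so the definition is not circular.

**Lemma 10.** *For any position and any history $U_0,\dots,U_k$, we can compute $\hat g_k$ with $R^22^{O(k+1)}$ expected queries and operations, so that over the fresh randomness*
$$\mathbb E|\hat g_k-g_k|\le\frac{50c}{R}\sum_{j=0}^k2^{j-k}B_j.$$

*Proof.* We always have $|\Delta_j|\le2R$ and $|\Delta_j-\Delta_{j-1}|\le4\alpha R\le4c/R$. On $[-2R,2R]$ we have $|(\ln\Phi)'|\le1+R/2$. So, for small $c$, the function $\Phi$ varies by a factor of at most $2$ between $\Delta_{j-1}$ and $\Delta_j$. Since $0\le\Psi''\le\Phi/4$,
$$Q_j:=\frac{\Phi(\Delta_j)}{\Phi(\Delta_{j-1})}\in[\tfrac12,2],\qquad |\Psi'(\Delta_j)-\Psi'(\Delta_{j-1})|\le\frac{2c}R\Phi(\Delta_j).\tag{4}$$

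*Sampling the important neighbors.* Let $\pi_j$ be the law of a neighbor run for $j$ steps, reweighted by $\Phi(\Delta_j)/B_j$. Since $\Delta_0=0$, one query samples $\pi_0$. To sample $\pi_j$, draw from $\pi_{j-1}$, advance the neighbor by one step, and accept with probability $Q_j/2\ge1/4$. Repeat until acceptance.

*Estimating $B_j$.* For a draw from $\pi_{i-1}$ advanced by one step, $Q_i$ has mean $B_i/B_{i-1}$. Its variance is at most three times its squared mean. For each $1\le i\le j$, average $2^{j-i}$ independent copies of $Q_i$, and multiply these averages. Since $B_0=1$, the product $\hat B_j$ has mean $B_j$, and
$$\mathbb E\hat B_j^2\le B_j^2\prod_{i\le j}(1+3\cdot2^{i-j})\le e^6B_j^2.$$

*Estimating an increment.* Multiply $\hat B_j$ by $(\Psi'(\Delta_j)-\Psi'(\Delta_{j-1}))/\Phi(\Delta_j)$, evaluated at an independent draw from $\pi_j$. The result is an unbiased estimate of $\mathbb E'[\Psi'(\Delta_j)-\Psi'(\Delta_{j-1})]$. By (4), its standard deviation is at most $2e^3cB_j/R$.

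*Estimating $g_k$.* For each $1\le j\le k$, average $4^{k-j}$ independent estimates of the $j$th increment. Their sum estimates $\mathbb E'\Psi'(\Delta_k)$, because $\Psi'(0)=0$. Estimate $\mathbb E[S\mid Y=y]$ from $\lceil R^2/c^2\rceil$ queries, with expected error at most $c/R\le cB_k/R$. The estimate of $\mathbb E'\Psi'(\Delta_k)$ enters $g_k$ with coefficient $2$, so we average four independent copies of it. The error bound follows from $2e^3+1\le50$.

*Cost.* Let $x_k$ be the sum of two worst-case expected costs: advancing a particle from step $k$, and sampling from $\pi_k$. The worst case is over positions and histories. Sampling from $\pi_j$ costs $O(x_{j-1})$. One estimate of the $j$th increment costs $O(\sum_{i<j}2^{j-i}x_i)$. Hence
$$x_k=O\Big(R^2+\sum_{i<k}4^{k-i}x_i\Big),$$
which gives $x_k\le R^22^{O(k+1)}$. ∎

### 4.4 Convergence

**Lemma 11.** *Let $\lambda=W_R(\varphi*h)/M$. Then $J_T\ge\lambda/4-3$.*

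*Proof.* Write $\bar B_k=\mathbb E\Phi(\Delta_k)$. The two particles are exchangeable and $\Psi'$ is odd. So, if $\xi$ is a bounded function of the first particle and $\xi'$ is the same function of the second,
$$\mathbb E[g_k\xi]=\mathbb E[S\xi]-\mathbb E[\Psi'(\Delta_k)(\xi-\xi')].\tag{5}$$
Apply Taylor's theorem to $\Psi$, and use (5) with $\xi=U_{k+1}-U_k$. The second-order term is at most $\frac12(4\alpha R)^2\cdot\frac12\bar B_k\le4c\alpha\bar B_k$. Thus
$$\frac{J_{k+1}-J_k}\alpha\ge\mathbb E\big[g_k(R\operatorname{sign}\hat g_k-U_k)\big]-4c\bar B_k.\tag{6}$$

Let $f$ attain $W_R(\varphi*h)$, so that $\mathbb E[Sf(Y)]=\lambda$. Put $F=f(Y)-f(Y')$. Since $|f|\le R$,
$$g_kR\operatorname{sign}\hat g_k\ge\tfrac12g_kf(Y)-2R|\hat g_k-g_k|.\tag{7}$$
By convexity of $\Psi$,
$$\Psi'(z)(z-F/2)=\tfrac12z\Psi'(z)+\tfrac12\Psi'(z)(z-F)\ge\tfrac18z^2\Psi(z)+\tfrac12\big(\Psi(z)-\Psi(F)\big).$$
Now use (5), Lemma 9(a), and the identity $\mathbb E[SU_k]=J_k+\mathbb E\Psi(\Delta_k)$. They give
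$$\mathbb E\big[g_k(\tfrac12f(Y)-U_k)\big]\ge\frac\lambda2-J_k-\frac{\sqrt2}2+\mathbb E\Big[\Big(\frac{\Delta_k^2}8-\frac12\Big)\Psi(\Delta_k)\Big]\ge\frac\lambda2-J_k-3+\frac{\bar B_k}{16}.$$
The last step uses $(z^2-9)\Psi(z)/16\ge-2$. Combining this with (6), (7) and Lemma 10,
$$J_{k+1}\ge(1-\alpha)J_k+\alpha\Big(\frac\lambda2-3\Big)+\alpha\Big(\frac{\bar B_k}{16}-104c\sum_{j\le k}2^{j-k}\bar B_j\Big).$$

Unroll this for $T$ steps. The weights $(1-\alpha)^{T-1-k}$ lie in $[1/e,1]$. So each $\bar B_j$ has total coefficient at least $\alpha(\frac1{16e}-208c)$, which is nonnegative for small $c$. Finally, $J_0=-1$ and $(1-\alpha)^T\le1/2$, which gives the claim. ∎

*Proof of Proposition 7.* The variable $SU_T-\Psi(\Delta_T)$ is bounded by $R+e^{R^2/2}=2^{O(d)}$. Since $T=O(d)$, Lemma 10 lets us sample it with $2^{O(d)}$ expected queries. By Lemma 8, we can therefore compute $\hat J$ with $|\hat J-J_T|\le1$, with probability $0.9$, in time $\tilde O(n)$.

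Output $V=4\hat M(\hat J+4)$. Lemma 11 gives $V\ge W_R(\varphi*h)$. Lemma 9(b) gives $V\le16W_R(h)+48M$. Conclude with $W_R(h)\le W_R(\chi\mu)$ and (3). ∎

## 5. Proof of Theorem 1

By Lemma 5, it suffices to estimate $\kappa=W_1(\mu)$ w.h.p. for a 1-sparse demand $\mu$. Let $f$ attain $\kappa$, and write $f_t=f*\gamma_t$.

The function $f-f_t$ is 2-Lipschitz and bounded by $t$. Moreover, $f_t-f_{2t}=\gamma_t*(f-f_{\sqrt3t})$. So for every finite signed measure $\nu$,
$$\langle f-f_t,\nu\rangle\le2W_t(\nu),\qquad\langle f_t-f_{2t},\nu\rangle\le2W_t(\gamma_t*\nu),\qquad\langle f_1,\nu\rangle\le W_1(\gamma_1*\nu).\tag{8}$$
Telescoping over powers of two gives
$$\kappa\le2W_\eta(\mu)+2\sum_{\eta\le t\le1}W_t(\gamma_t*\mu).$$
For each term, Lemma 6 or Proposition 7 gives, in time $\tilde O(n)$, an upper estimate that is $O(\kappa)$. There are $O(\log d)=O(\log\log n)$ terms. The initial projection takes time $O(nD\log n)$. ∎

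## 6. Proof of Theorem 2

Keep $\mu$, $\kappa$ and $f$ as in Section 5. Let $K=\Theta(1/\delta)$ be a sufficiently large power of two. Put $k_l=k_0^{0.9^l}$, and choose $L=O(\log(1/\delta))$ with $k_L\le n^{\delta/4}$. We may assume that $n$ is large in terms of $\delta$; in particular $\eta<1/K$. Exponents written $n^{-\Omega(1)}$ may depend on $\delta$. The scales $r,s,t$ range over powers of two in $[\eta,1]$.

### 6.1 Radii adapted to the density

For $\tau$ uniform in $[0,1)$, define the rounding $[w]_\tau=2^{\lfloor\log_2w+\tau\rfloor}$. It is monotone, fixes powers of two, and lies in $(w/2,2w)$. Its mean is a 2-Lipschitz function of $w$, so
$$\mathbb E\big|[w]_\tau-[w']_\tau\big|\le2|w-w'|.\tag{9}$$

Build a $K$-spanner $G$ on $\operatorname{supp}\mu$. For $1\le l\le L$, sample $Z_l\subseteq\operatorname{supp}\mu$ at rate $10\ln n/k_l$. Draw one $\tau$. Using shortest paths in $G$, compute for all $x$
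$$w_0=1/K,\qquad w_l(x)=\min\big\{w_{l-1}(x),\ \max\{\eta,\ d_G(x,Z_l)/K^2\}\big\},\qquad r_l(x)=[w_l(x)]_\tau.$$
Let $\mu_{l,r}$ be the restriction of $\mu$ to $\{r_l=r\}$. Each $w_l$ is 1-Lipschitz, and distinct powers of two satisfy $r+r'\le3|r-r'|$. So (9) and Lemma 3 give
$$\mathbb E\sum_rW_r(\mu_{l,r})\lesssim\kappa.\tag{10}$$

If $l\ge1$ and $r_l(x)=r>\eta$, then $\operatorname{dist}(x,Z_l)\ge Kw_l(x)>Kr/2$. Together with 1-sparsity for $l=0$, this shows that w.h.p. the following holds.

**(S)** If $r_l(x)=r>\eta$, the open ball of radius $Kr/2$ around $x$ contains at most $k_l$ support points. If also $l<L$, it contains $\tilde O(k_l^{0.1})$ points of $Z_{l+1}$.

By (T2), we can then list the points of $Z_{l+1}$ within distance $2r$ of such an $x$ in expected time $n^{O(1/K)}k_l^{0.1}\le n^{0.1}$. Call this a *range query*.

For $l<L$, define
$$s_l(x)=\big[\min\{r_l(x),\ \max\{\eta,\operatorname{dist}(x,Z_{l+1})\}\}\big]_\sigma.$$
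Here $\sigma$ is a second uniform offset, which we average over and never sample. One range query determines the distribution of $s_l(x)$. From $\operatorname{dist}\le d_G\le K\operatorname{dist}$ we get
$$r_{l+1}\le s_l\le\min\{r_l,\ 4K^2r_{l+1}\}.$$

With all radii evaluated at the same point as the functions, we have
$$f=f_{1/K}+(f-f_{r_L})+\sum_{l<L}\mathbb E_\sigma(f_{r_{l+1}}-f_{s_l})+\sum_{l<L}\mathbb E_\sigma(f_{s_l}-f_{r_l}).\tag{11}$$
We compute an upper estimate for the integral of each of these four parts against $\mu$.

**First part.** By (8), $O(\log K)$ calls to Proposition 7 give an upper estimate of size $O(\kappa\log K)$.

**Second part.** By (8), this part is at most $2\sum_rW_r(\mu_{L,r})$. For $r=\eta$, use Lemma 6. For $r>\eta$, use (S) and (T2) to list the $O(nk_L)$ pairs at distance at most $2r$. Then add a sink at distance $r$ and apply (T1). By (10), the estimate has expected size $O(\kappa)$.

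**Third part.** Fix $l$, and let
$$\psi_{r,t}(x)=\mathbf 1_{r_l(x)=r}\ \mathbf 1_{r_{l+1}(x)\le t}\ \Pr_\sigma[s_l(x)>t].$$
The $l$th term equals $\sum_{r,t}\langle f_t-f_{2t},\psi_{r,t}\mu\rangle$. By (8), it is at most $2\sum_{r,t}W_t(\gamma_t*(\psi_{r,t}\mu))$. Only $t<r$ contributes. Apply Proposition 7, with the two indicators defining the demand and the probability serving as $\chi$.

We have $\sum_{r,t}\psi_{r,t}\le\log_2(4K^2)$. Consider the sum $\sum_{r,t}t|\psi_{r,t}(x)-\psi_{r,t}(y)|$.

* If $r_l(x)\ne r_l(y)$, it is at most $r_l(x)+r_l(y)$.
* Otherwise, it is at most $|r_{l+1}(x)-r_{l+1}(y)|+\mathbb E_\sigma|s_l(x)-s_l(y)|$.

By (9), its expectation is $O(|x-y|)$. Lemma 3 now gives $\mathbb E\sum_{r,t}W_t(\psi_{r,t}\mu)\lesssim\kappa\log K$. In the same way, each of the $O(\log^2d)$ additive terms from Proposition 7 has expectation $O(2^{-d/2}\kappa)$. Over all $l$, the estimates have expected total $O(\kappa L\log K)$.

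### 6.2 The fourth part

This part may span many scales, and we handle them together. Fix $l<L$ and $r>\eta$; the class $r=\eta$ contributes zero. Write
$$\nu=\mu_{l,r},\quad k=k_l,\quad Z=Z_{l+1},\quad\chi_s(x)=\Pr_\sigma[s_l(x)=s],\quad\beta_s=\gamma_s*(\chi_s\nu)\quad(s\le r).$$
Each $\chi_s$ is $O(1/s)$-Lipschitz on $\operatorname{supp}\nu$. Call a quantity *negligible* if it is at most $n^{-\Omega(1)}W_r(\nu)$.

**Lemma 12.** *In time $n^{1+O(1/K)}$ we can compute $H\ge0$ such that w.h.p. $H\lesssim W_r(\nu)$ and*
$$\sum_s\langle f_s-f_r,\chi_s\nu\rangle\lesssim H+\sum_sW_s(\beta_s)+n^{-\Omega(1)}W_r(\nu).$$

*Proof.* We map the measures $\beta_s$ to a small set of points in an auxiliary space, and learn their image by sampling.

**Step 1: sampling $\beta_s$.** Apply Lemma 4 to $\nu$ at scale $u=s/\sqrt d$. Let $\omega_e\le2$ be the cost of $e$ divided by $u$, and let $\omega=\sum_e\omega_e$. Since $r/u\le\mathrm{polylog}\,n$, we have $\omega\le\tilde O(1)W_r(\nu)/r$.

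Choose $e$ with probability $\omega_e/\omega$. If $e$ is a pair with positive end $a$ and negative end $a'$, draw $Y\sim a+\gamma_s$ and set
$$\Gamma=\frac\omega{\omega_e}\Big(\chi_s(a)-\chi_s(a')\frac{\gamma_s(Y-a')}{\gamma_s(Y-a)}\Big).$$
If $e$ is a single at $a$, draw $Y$ in the same way and set $\Gamma=\pm\omega\chi_s(a)$, according to its sign. The likelihood ratio above has mean $1$ and variance $e^{\omega_e^2}-1\lesssim\omega_e^2$. Hence
$$\beta_s=\mathbb E[\Gamma\delta_Y],\qquad r\,(\mathbb E\Gamma^2)^{1/2}\le\tilde O(1)W_r(\nu).\tag{12}$$
Call the sample *typical* if $|Y-a|\le2s$. This fails with probability $e^{-\Omega(d)}$. If $s<r$, a typical sample with $\Gamma\ne0$ has $\operatorname{dist}(Y,Z)\le5s$, because $\chi_s$ is supported within $2s$ of $Z$.

**Step 2: the auxiliary space.** Draw $\Pi$ as in (F1), with $q=\lceil(\ln k)/500\rceil$ rows. Then $55^q\le k^{0.01}$. Fix an absolute constant $C$ for which (F1) fails with probability at most $k^{-2}$. Call $z\in Z$ *good* if $\|\Pi(z-z')\|_1\ge|z-z'|/C$ for all $z'\in Z$ within distance $r$ of $z$.

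The space $\mathcal V$ consists of a sink $\bot$ and all pairs $(z,p)$ with $z$ good, $p\in\mathbb R^q$, and $\|p-\Pi z\|_1\le r/(100C)$. With $\theta=r/(4C)$, set
$$d_{\mathcal V}\big((z,p),(z',p')\big)=\min\{\theta,\|p-p'\|_1\}\quad\text{if }|z-z'|\le r.$$
All other distances between distinct elements equal $\theta$. If a distance is less than $\theta$, goodness gives $|z-z'|\le C\theta+r/50<r/2$. Two such steps therefore move $z$ by less than $r$. So the triangle inequality holds, and $d_{\mathcal V}$ is a pseudometric.

**Step 3: the map.** Let $\epsilon=1/(600C^2)$. For $s>\epsilon r$, set $v(y,s)=\bot$. For $s\le\epsilon r$, let $z$ be the point of $Z$ nearest to $y$. Suppose that
$$|y-z|\le5s,\qquad z\text{ is good},\qquad\|\Pi(y-z)\|_1\le5Cs.$$
Then set $v(y,s)=(z,p)\in\mathcal V$, where $p$ is the rounding of $\Pi y$ to a randomly shifted lattice of spacing $Cs/q$. Otherwise, say that $(y,s)$ *fails*, and set $v(y,s)=\bot$.

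By (S) and (F1), a typical sample with $\Gamma\neq0$ fails with probability at most $(k+1)k^{-2}$ over $\Pi$. By (12) and Cauchy–Schwarz, the quantity
$$\mathcal E=r\sum_s|\beta_s|\{y:(y,s)\text{ fails}\}$$
has negligible expectation. Next, for fixed $(y,s)$ and $(y',s')$,
$$\mathbb E\big[d_{\mathcal V}(v(y,s),v(y',s'))\,\mathbf 1_{\text{neither fails}}\big]\lesssim|y-y'|+|s-s'|.\tag{13}$$
To see this, consider three cases.

* If both scales exceed $\epsilon r$, the left side is zero.
* If exactly one does, or if $|y-y'|>r/2$, the right side is $\Omega(\theta)$.
* Otherwise $|z-z'|\le r$, so the distance is at most $\|p-p'\|_1$. Its mean is $|y-y'|$ if $s=s'$, and is at most $|y-y'|+O(s+s')$ if $s\ne s'$.

Let $\zeta$ be the image under $v$ of the measure $\beta=\sum_s\beta_s\otimes\delta_s$ on $\mathbb R^{d+1}$. Define
$$H^*=\sup\{\langle F,\zeta\rangle:F\text{ is 1-Lipschitz on }\mathcal V,\ F(\bot)=0\}.$$

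**Step 4: the upper bound.** The measure $\beta$ is the average image of $\nu$ under the map $x\mapsto(x+s_l(x)\xi,\ s_l(x))$, over $\sigma$ and $\xi\sim\gamma_1$. By (9), this map is $O(1)$-Lipschitz in expectation. Hence $W_r(\beta)\lesssim W_r(\nu)$.

Push an optimal plan for $W_r(\beta)$ through $v$. Its marginals are dominated by $\beta^\pm$, so pairs with a failing end cost at most $\mathcal E$ in total. By (13), $\mathbb EH^*\lesssim W_r(\nu)$.

**Step 5: the lower bound.** The function $g=f-f_r$ is 2-Lipschitz and bounded by $r$. By goodness, the assignment $F(z,\Pi z)=g(z)$, $F(\bot)=0$ is $O(1)$-Lipschitz. Extend it to $\mathcal V$ with the same Lipschitz constant.

Put $g_s=f-f_{\sqrt{r^2-s^2}}$, where $f_0=f$. Then $g_s$ is 2-Lipschitz, $|g_s-g|\le s$, and $\gamma_s*g_s=f_s-f_r$. With $E_s(y)=g_s(y)-F(v(y,s))$,
$$\sum_s\langle f_s-f_r,\chi_s\nu\rangle=\langle F,\zeta\rangle+\sum_s\langle E_s,\beta_s\rangle.$$
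The first term is $O(H^*)$.

We have $|E_s|\lesssim r$ everywhere. When $(y,s)$ does not fail, we also have $|E_s(y)|\lesssim s$. This is immediate for $s>\epsilon r$. For $s\le\epsilon r$, it follows from $|y-z|\le5s$ and $\|p-\Pi z\|_1\le6Cs$.

Now take an optimal plan $(\pi_s,e_s)$ for each $W_s(\beta_s)$. Then
$$\sum_s\langle E_s,\beta_s\rangle\lesssim\mathcal E+\sum_s\Big(s\|e_s\|_1+\int\big(|y-y'|+d_{\mathcal V}(v(y,s),v(y',s))\mathbf 1_{\text{neither fails}}\big)\,d\pi_s\Big).$$
These plans do not depend on $\Pi$ or on the lattice shifts. By (13), the right side has expectation $O(\sum_sW_s(\beta_s))$ plus a negligible term. By Markov's inequality, $H^*$ satisfies both bounds of the lemma with probability $0.95$.

**Step 6: computation.** For each $s\le\epsilon r$, draw $m=\lceil n/\sqrt k\rceil$ samples as in Step 1, and give the atypical ones weight zero. One range query at $a$ determines $\Gamma$ and $v(Y,s)$, including the goodness of $z$. The total time is $n^{1+O(1/K)}$.

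By (F3), $v(\cdot,s)$ takes at most $N=|Z|55^q+1=\tilde O(nk^{-0.89})$ values. The weighted empirical measure therefore has expected $\ell_1$ error at most
$$\big(\sqrt{N/m}+e^{-\Omega(d)}\big)(\mathbb E\Gamma^2)^{1/2}.$$
The test functions defining $H^*$ are bounded by $\theta$. So by (12), replacing $\zeta$ with the sum of these empirical measures changes $H^*$ negligibly in expectation.

Finally, form a graph on the sampled elements of $\mathcal V$. Join each element to $\bot$, and join two elements if their points $z,z'$ are within distance $r$. The range queries have already found these pairs. By (S), each element other than $\bot$ has $\tilde O(k^{0.11})$ neighbors, so there are $o(n)$ edges. With edge lengths $d_{\mathcal V}$, the shortest-path distance equals $d_{\mathcal V}$. Apply (T1), with $\bot$ absorbing the net demand, and take the median of independent repetitions. ∎

### 6.3 Conclusion

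Proposition 7 gives upper estimates for the terms $W_s(\beta_s)$ in Lemma 12. Their sum is $O(W_r(\nu))$, because (9) and Lemma 3 give $\sum_sW_s(\chi_s\nu)\lesssim W_r(\nu)$. By (10), the estimates for the fourth part of (11) have expected total $O(L\kappa)$.

Let $V$ be the sum of all estimates for the four parts. Apply Markov's inequality over $\tau$ to the upper bounds we proved for them. With probability at least $0.9$,
$$\kappa\le O(V)+n^{-\Omega(1)}L\kappa\qquad\text{and}\qquad V\lesssim\kappa L\log K.$$
So a constant multiple of $V$ approximates $\kappa$ within a factor $O(L\log K)=O(\log^2(1/\delta))$. The running time is $n^{1+O(1/K)+o(1)}k_L\le n^{1+\delta/2}$. Boosting by medians and applying Lemma 5 proves Theorem 2. ∎
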